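\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assu}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rat}{\dashrightarrow}
\title{The structure of canonical covers of large geometric genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $X$ be a minimal surface of general type whose canonical image $\Sigma$ is a surface. Beauville \cite{Be} showed that either $p_g(\Sigma)=0$, or $p_g(\Sigma)=p_g(X)$ and the minimal model $S$ of $\Sigma$ has birational canonical map. In the second case $X\rat S$ is called a \emph{canonical cover} if it is not birational.

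The first unbounded sequence of canonical covers is also due to Beauville. Mendes Lopes and Pardini \cite{MP1} proved that it accounts for almost all covers with $K_X^2=6p_g-14$ and $q\ge2$, and pointed out how little is understood when there is no Albanese map to work with. Further sequences were obtained from generating pairs by Ciliberto, Pardini and Tovena \cite{CPT1,CPT2}, and from abelian covers by Nguyen Bin \cite{Bi}; see the survey \cite{MP2}. The structure results in these papers assume either special invariants or a special construction.

This paper gives a structure theorem for all canonical covers outside a bounded family. The only hypothesis is the following.

\begin{assu}\label{assu}
$\phi\colon X\rat S$ is a dominant map of degree at least $2$ between minimal surfaces of general type, $p_g(X)=p_g(S)=p_g$, and the canonical map of $S$ is birational.
\end{assu}

We say that $\phi$ is of \emph{product type} if $X$ is the fibre product of two double covers with $p_g=1$ of a K3 or abelian surface, and $S$ is the third intermediate quotient. We also include a twisted form, in which monodromy exchanges the two factors (Definition \ref{product}).

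\begin{thm}\label{main}
There is a constant $N$ such that, if \ref{assu} holds and $p_g\ge N$, then one of the following occurs.
\begin{itemize}
\item[a)] $\deg\phi=2$ and $\phi$ is of product type.
\item[b)] $S$ has a fibration $f\colon S\to C$ over a rational or elliptic curve, whose general fibre has genus at most $21$, or is bielliptic of genus at most $N$. The Hodge bundle of $X$ over $C$ is $f_*\omega_f\oplus\mathcal E$, with $0\le\deg\mathcal E\le\operatorname{rk}\mathcal E$.
\end{itemize}
\end{thm}

Covers as in b) are said to be of \emph{fibred type}. In them the Jacobians of the fibres form a family of large degree, while the Prym varieties form one of bounded degree. This is the mechanism of Beauville's examples, where $\mathcal E$ is trivial. Neither type can be omitted. We have not computed $N$, and we do not claim that $21$ is optimal or list the families in b).

The proof starts from the observation that $K_S^2\le4\chi(\OO_S)$ whenever a map of degree at least $2$ onto $S$ preserves $p_g$. Most of the work then goes into the next theorem, which therefore applies to all such maps.

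\begin{thm}\label{maintwo}
There is a constant $\gamma_0$ with the following property. Let $S$ be a minimal surface of general type with $K_S^2\le4\chi(\OO_S)$ which is not covered by curves of canonical degree at most $\gamma_0$. Then $K_S^2>3\chi(\OO_S)$, and $S$ is birationally a double cover of a surface of Kodaira dimension at most $0$.
\end{thm}

Reid \cite{Re} conjectured that pencils of bounded genus exist when $K^2\le(4-\epsilon)\chi$, and proposed to find them through the quadrics containing the canonical image; see \cite{Ko} for even surfaces. We follow his proposal, but must reach the line $K^2=4\chi$ itself, on or near which covers of product type lie. Surfaces on that line were classified in \cite{BPS} under the assumption of maximal Albanese dimension. The results on finite sets that we need are first order cases of a conjecture of Eisenbud and Harris \cite{Ha}; see \cite{Pe} for earlier cases and \cite{CZ} for an analogue over function fields.

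Section 1 fixes notation, section 2 proves the inequality $K_S^2\le4\chi$, and section 3 gives examples. Section 4 deals with finite sets of points and section 5 proves Theorem \ref{maintwo}. The last two sections treat the two types and complete the proof of Theorem \ref{main}.

\section{Notation and conventions}

We work over $\C$ and write $\chi(S)=\chi(\OO_S)$. For spaces $U,U'$ of sections or functions, $UU'$ is the span of all products, $U^2=UU$, and $U(-\sum a_ix_i)$ is the subspace vanishing to order at least $a_i$ at $x_i$. We say that $U$ \emph{separates $a$-jets} at $x$ if it surjects onto $\OO/\m_x^{a+1}$, and that $U$ is \emph{birational} if the map it defines is birational onto its image. We use freely the inequalities of Noether, of Bogomolov--Miyaoka--Yau, and of Castelnuovo ($K^2\ge3p_g-7$ if the canonical map is birational).

If $F_t$ is a linear map depending linearly on a parameter $t$, then
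\begin{equation}\label{generic}
F_{t'}(\ker F_t)\subset\operatorname{im}F_t\qquad\text{for general $t$ and all $t'$.}
\end{equation}
This follows by differentiating a local section of the kernel.

If an involution of a smooth surface fixes $t$ isolated points and a curve $R$, its holomorphic and topological Lefschetz numbers are
\begin{equation}\label{lef}
(t-KR)/4\qquad\text{and}\qquad t-KR-R^2 .
\end{equation}

For $S$ minimal of general type, $\gamma(S)$ is the least value of $K_SC$ for an irreducible curve $C$ through a very general point. If $\gamma(S)^2<K_S^2$, the index theorem gives $C^2=0$ for a curve attaining it. Then $S$ has a fibration of genus $\gamma(S)/2+1$.

\section{The set-up}

The following use of the fixed point formulas is modelled on work on cohomologically trivial automorphisms, such as \cite{CL}.

\begin{prop}\label{sign}
Let $\phi\colon X\rat S$ be a dominant map of minimal surfaces of general type with $p_g(X)=p_g(S)$. If $\deg\phi\ge3$, then $K_S^2\le3\chi(S)$. If $\deg\phi=2$ and $B\subset S$ is the branch curve, then
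\[K_S^2+K_SB\le4\chi(S).\]
\end{prop}
\begin{proof}
We have $\chi(X)\le\chi(S)$, so the first claim follows from $(\deg\phi)K_S^2\le K_X^2\le9\chi(X)$.

In degree $2$, let $R$ be the fixed curve of the covering involution. Let $q^-$ and $\rho$ be the dimensions of the anti-invariant parts of $H^1(\OO_X)$ and $H^2(X,\C)$. The two Lefschetz numbers are $\chi(X)+2q^-$ and $c_2(X)-2\rho+8q^-$. So \eqref{lef} and Noether's formula give
\[K_X^2-R^2=8\chi(X)-2\rho\le8\chi(S).\]
Blow up the isolated fixed points. The quotient $W$ is smooth and has a birational morphism to $S$. On the blow-up, let $K$ and $P$ be the pull-backs of $K_X$ and $K_S$. The pull-back of $K_W$ is $K-R=P+G$, where $G\ge0$, $PG=0$ and $G^2\le0$. Since $K$ is nef,
\[K^2-R^2=(P+G)(2K-P-G)\ge2KP-P^2=P^2+2PR .\]
An exceptional curve $E$ of the blow-up has $PE=0$: this is clear if $E$ is contracted in $S$, and otherwise follows from $(P+G)E=0$ and $GE\ge0$. Hence $PR=K_SB$. Since $P^2=2K_S^2$, we are done.
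\end{proof}

Let $Z\rat Y'\rat Y$ be maps of degree $2$, where $Y$ is irreducible and $Y'$ is either irreducible or two copies of $Y$. The \emph{Weil restriction} of $Z$ is the cover of $Y$ of degree $4$ whose general fibre consists of the pairs $(z_1,z_2)$, with $z_i\in Z$ lying over the two points of the fibre of $Y'$. It has an involution that changes both $z_i$. If $Y'$ is two copies of $Y$, it is the fibre product of the two components of $Z$.

\begin{defn}\label{product}
A double cover $X\rat S$ is of product type if, birationally, $X$ is such a Weil restriction and $S$ is its quotient by this involution, where $Y$ and the components of $Y'$ are K3 or abelian surfaces and each component of $Z$ has $p_g=1$.
\end{defn}

\section{The examples}

\noindent{\bf 1. Fibred type.} In Beauville's examples (see \cite{MP1}), $\Sigma$ is a divisor of bidegree $(1,n)$ in the product of a Kummer quartic with $\mathbf P^1$, and $X$ is induced by the abelian surface. The fibres have genus $3$ and the Prym variety is constant. Here $K_S^2=3p_g-7$. By \eqref{double} below, a double cover of a K3 or abelian surface has $K^2\ge4\chi-16$. So these covers are not of product type for large $n$.

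\medskip\noindent{\bf 2. Product type.} The following construction is close in spirit to \cite{Bi}. For $i=1,2$, let $E_i$ be an elliptic curve with a line bundle $D_i$ of degree $b\ge3$ and a line bundle $\eta_i$ of order $2$. On $Y=E_1\times E_2$ put $L_1=D_1\boxtimes\eta_2$ and $L_2=\eta_1\boxtimes D_2$. Let $Z_i\to Y$ be the double cover associated with $L_i$ and branched on $2b$ fibres of the $i$-th projection. Since $h^0(L_i)=0$, we have $p_g(Z_i)=1$.

The third quotient $\Sigma$ of $X=Z_1\times_YZ_2$ is a nodal double cover of $Y$ associated with the very ample bundle $L_1\otimes L_2$. So its canonical map is birational, and $p_g(X)=p_g(\Sigma)=b^2+1$. Every curve on $\Sigma$ has canonical degree at least $b$. So these covers are not of fibred type for large $b$.

\section{Points in symmetric position}

Throughout this section $\Gamma$ is a set of $d$ points, $A\subset\C^\Gamma$ is a subspace of dimension $m$, and $\lambda\in\C^\Gamma$ is a nowhere zero function with
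\begin{equation}\label{cubic}
\sum_{p\in\Gamma}\lambda(p)F(p)=0\qquad\text{for all }F\in A^3 .
\end{equation}
Orthogonality refers to the pairing $\sum\lambda uv$. Thus $A^2\perp A$ and $m\le\dim A^2\le d-m$.

We assume that the data are \emph{symmetric}: they are general in an irreducible family whose monodromy is the full symmetric group of $\Gamma$. A statement about dimensions or vanishing that involves labelled points is then invariant under permutations of $\Gamma$. In particular any $m$ points impose independent conditions on $A$. For $D\subset\Gamma$, the space $A(-D)\subset\C^{\Gamma\setminus D}$ satisfies the same assumptions.

Let $I=\ker(\Sym^2A\to\C^\Gamma)$. Let $J\subset I$ be a subspace belonging to the symmetric data, and put $J_D=J\cap\Sym^2A(-D)$. Write $e_p$ for evaluation at $p$. For a functional $t$ on $A$, let $e_pt$ be the functional $ab\mapsto t(a)b(p)+a(p)t(b)$ on $\Sym^2A$. For $p\notin D$ define
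\[T_p(J,D)=\{t\in A(-D)^*:\ e_pt\text{ kills }J_D\}/\C e_p\ \subset\ A(-D-p)^* .\]
This is the tangent space at $p$ to the scheme cut out by $J_D$. For $|D|=i$ let $\tau_J(i)$ be its dimension, and let $h_J(i)=\dim\Sym^2A(-D)/J_D$. By duality,
\begin{equation}\label{drop}
h_J(i)-h_J(i+1)=1+\tau_J(i).
\end{equation}
The restriction $T_p(J,D)\to T_p(J,D+q)$ is injective unless $e_q\in T_p(J,D)$. In that case, by symmetry, $T_p(J,D)$ is the whole space. Hence
\begin{equation}\label{mono}
\tau_J(i+1)\ge\min\{\tau_J(i),\,m-i-2\}.
\end{equation}

\begin{lem}\label{fill}
If $\dim A^2\le3m$ and $j=m-|D|\ge2\sqrt m$, then $A(-D)A=A^2(-D)$.
\end{lem}
\begin{proof}
Use the values at a set $D^+\supset D$ of $m$ points as coordinates on $A$, and regard $(A^2)^*$ as a space of symmetric matrices. It contains the diagonal matrices. If the claim fails, it contains a non-diagonal matrix supported on $D\times D$.

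Write $D^+=D_0\sqcup D_1$ with $|D_1|=j+2$. By symmetry, for distinct $p,q\in D_1$ there is a matrix in $(A^2)^*$ with nonzero $(p,q)$ entry, supported on the rows and columns in $D_0\cup\{p,q\}$. These matrices are independent modulo the diagonal ones. So $\binom{j+2}2\le2m$, a contradiction.
\end{proof}

The next proof begins, as Castelnuovo's lemma does, with the relations of a pencil.

\begin{prop}\label{start}
If $\dim A^2\le2.74\,m$ and $m$ is large, then $\tau_I(0)\ge1$.
\end{prop}
\begin{proof}
Let $j=\lceil2\sqrt m\rceil$, choose $D$ with $|D|=m-j$, and put $G=A(-D)$. Let $s,s',w\in G$ be general; they have no zeros outside $D$. Put $P=sA+s'A$, write $\dim P=2m-k$, and let $e$ be the codimension of $P$ in $A^2(-D)$. Then
\begin{equation}\label{ke}
k-e=3m-j-\dim A^2\ge0.26\,m-j .
\end{equation}

\emph{Step 1: extending $s/s'$ over $D$.} Consider the $k$-dimensional space of relations $sb+s'b'=0$ with $b,b'\in A$. For two such relations, $b_1b_2'-b_2b_1'\in A^2$ vanishes outside $D$. An element of $A^2$ supported on $D$ is zero, because it is orthogonal to $A$ and $A\to\C^D$ is onto. So at each $p\in D$ the vectors $(b(p),b'(p))$ span at most a line. They do span a line, since otherwise symmetry would give $k\le j$. This line is not a coordinate axis, as $(s,s')$ is general.

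Hence $s/s'$ extends to $y\in\C^\Gamma$ with $b'=-yb$ for all relations. The elements $b$ form a space $B\subset A$ of dimension $k$ with no common zero on $D$, and $yB\subset A$.

\emph{Step 2: extending $g/s'$ over $D$.} By \eqref{generic}, $GB\subset P$. Let $g\in G$ and $b_1,b_2\in B$, and write $gb_i=sa_i+s'a_i'$. The function $ya_i+a_i'$ depends only on $gb_i$. The element $b_2(ya_1+a_1')-b_1(ya_2+a_2')$ of $A^2$ is supported on $D$, so it vanishes. Therefore $g/s'$ extends to $\hat g\in\C^\Gamma$, linearly in $g$, in such a way that $\hat s'=1$ and
\[\hat GB\subset A+yA .\]
Note also that $B(A+yA)\subset A^2$.

\emph{Step 3: two auxiliary subspaces.} For $c\in B$, the function $\hat wc$ is orthogonal to $P$ and to $BA$, since all the products involved lie in $A^3$. The space $BA$ surjects onto $\C^D$, so $P+BA$ has codimension at most $e$ in $A^2$. Thus
\[B_0=\{c\in B:\ \hat wc\perp A^2\}\]
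has dimension at least $k-e>j$. By symmetry it has no common zero on $D$.

The space $F=A+yA+\hat wA$ is orthogonal to $B_0A$. So $F$ has no nonzero element supported on $D$, and multiplication by $s'$ embeds $F/(A+yA)$ into $A^2(-D)/P$. Hence
\[A_0=\{a\in A:\ \hat wa\in A+yA\}\]
has dimension at least $m-e$. Applying \eqref{generic} to the maps $\hat g\colon A\to\C^\Gamma/(A+yA)$ gives $\hat GA_0\subset F$.

\emph{Step 4: $\hat GA$ has no nonzero element supported on $D$.} Otherwise, by symmetry, it contains an element $z$ with support exactly $D$. Steps 2 and 3 give $zB\perp B$ and $zA_0\perp B_0$. Restriction to $D$ lowers the dimension of a subspace of $A$ by at most $j$. So
\[2(k-j)\le m-j,\qquad (m-e-j)+(k-e-j)\le m-j .\]
The second inequality and \eqref{ke} give $k\ge2(k-e)-j\ge0.52\,m-3j$. For large $m$ this contradicts the first.

Now fix $p\in D$. By Step 4, the rule $ga\mapsto\hat g(p)a(p)$ defines a functional on $GA$. It is nonzero and kills $GA(-p)$. If $\tau_I(0)=0$, then $A(-p)^2=A^2(-p)$ by \eqref{drop}. Lemma \ref{fill} for $A(-p)$ would then give $GA\subset GA(-p)$, a contradiction.
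\end{proof}

\begin{lem}\label{gap}
Choose $t_p\in A^*$ for every $p\in\Gamma$, and let $\mathcal D\subset\C^\Gamma$ be the space of functions $p\mapsto e_pt_p(Q)$ with $Q\in I$. If $\mathcal D$ contains a nowhere zero function, then $\dim\mathcal D\ge m-d/4$.
\end{lem}
\begin{proof}
Let $Q\in I$ give such a function, with values $c_p$. A module over the Clifford algebra of $Q$ provides a matrix $L$ of some size $r\times r$, with entries in $A$, such that $L^2=Q\cdot\mathrm{Id}$ over $\Sym^2A$. Put $L_p=e_p(L)$ and $L'_p=t_p(L)$. Then
\[L_p^2=0,\qquad L_pL_p'+L_p'L_p=c_p\,\mathrm{Id}.\]
It follows that $\ker L_p=\operatorname{im}L_p$, so $L_p$ has rank $r/2$.

Let $Z\subset A^{\oplus r}$ be the space of vectors $v$ with $Lv=0$ on $\Gamma$. For $v\in Z$ the entries of $Lv$ lie in $I$, and we obtain a map $Z\to\mathcal D^{\oplus r}$. If $v$ is in its kernel, then $L_p'v(p)+L_pt_p(v)=0$ for all $p$. Applying $L_p$ and using $L_pv(p)=0$ gives $c_pv(p)=0$. Hence $\dim Z\le r\dim\mathcal D$. The same holds for the space $Z'$ attached to the transpose of $L$.

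The bilinear form $\sum_p\lambda(p)\,u(p)^{T}L_p\,v(p)$ on $(\C^\Gamma)^{\oplus r}$ has rank $rd/2$. By \eqref{cubic} it vanishes on $A^{\oplus r}\times A^{\oplus r}$. So $(rm-\dim Z)+(rm-\dim Z')\le rd/2$, which gives the claim.
\end{proof}

\begin{prop}\label{lift}
Fix $\epsilon>0$ and $l$, and let $m$ be large. Assume that $d\le(4-\epsilon)m$ and $\dim I/J\le\epsilon m/8$. If $\tau_J(l)\ge1$, then $\tau_I(0)\ge1$.
\end{prop}
\begin{proof}
We have $h_J(0)\le3m$. By \eqref{drop} and \eqref{mono}, $\tau_J(i)\le3$ for $i\le m/10$. In that range the restriction maps are injective and $\tau_J$ is non-decreasing. So there is $i$ with $1\le i\le l+7$ and $\tau_J(i)=\tau_J(i+1)=\tau_J(i+2)=\tau\ge1$.

It suffices to prove $\tau_I(i-1)\ge\tau$. Indeed this forces $\tau_J(i-1)=\tau$, and we can repeat the argument. Projecting from $i-1$ points changes $m$ and $d$ by a bounded amount, so we may take $i=1$.

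Fix $p$. For distinct $q,q',q''\ne p$, the restrictions
\[T_p(J,q)\to T_p(J,q+q')\to T_p(J,q+q'+q'')\]
are isomorphisms. An element $t^{q_0}\in T_p(J,q_0)$ therefore determines elements $t^q\in T_p(J,q)$ that agree with it on $A(-p-q-q_0)$. Any two of these agree on $A(-p-q-q'-q_0)$, and hence on $A(-p-q-q')$.

The functionals $t^{q_0}$ and $t^{q_1}$ glue to $t\in A(-p)^*$. It restricts to every $t^q$, because $A(-p-q)=A(-p-q-q_0)+A(-p-q-q_1)$. We obtain a space $\widetilde T_p\subset A^*/\C e_p$ of dimension $\tau$ that restricts to $T_p(J,q)$ for all $q\neq p$.

Let $H\subset(\Sym^2A)^*$ be spanned by the annihilator $J^\circ$ and all $e_pt$ with $p\in\Gamma$, $t\in\widetilde T_p$. Then $H$ kills $J_q$ for every $q$, so $H\subset J^\circ+e_qA^*$. If $e_qt\in H$, then it kills $J_{q'}$, so $t$ restricts to an element of $T_q(J,q')$. Such $t$ form a space of dimension at most $\tau+2$. Thus $\dim H/J^\circ\le5$.

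Choose the $t_p\in\widetilde T_p$ general. The space $\mathcal D$ of Lemma \ref{gap} then has dimension at most $5+\dim I/J<m-d/4$. If it were nonzero, by symmetry it would contain a nowhere zero function. Hence $\mathcal D=0$, that is, $\widetilde T_p\subset T_p(I,\emptyset)$.
\end{proof}

\section{Surfaces with $K^2\le4\chi$}

In this section we prove Theorem \ref{maintwo}. We consider a sequence of minimal surfaces $S$ of general type with $K_S^2\le4\chi(S)$ and $\gamma(S)\to\infty$. Every assertion is meant for all but finitely many terms of the sequence.

Put $V=H^0(K_S)$ and $n=p_g(S)$. Since $\gamma(S)\le5K_S^2$, we have $n\to\infty$. Moreover
\begin{equation}\label{basic}
K_S^2\le4n+4,\qquad\dim V^2\le h^0(2K_S)\le5n+5,\qquad q(S)=o(n).
\end{equation}
For the last estimate, suppose first that the Albanese image is a surface. Then $K_S^2=4\chi(S)$ by \cite{Pa}, and so $q=2$ by \cite{BPS}. If it is a curve, Arakelov's inequality gives $K_S^2\ge4(q-1)\gamma(S)$.

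A subspace $U\subset V$ is called \emph{large} if $\dim U\ge\delta n$, for some $\delta>0$ fixed in advance.

\begin{lem}\label{jets}
Let $U$ be large, let $a$ be a fixed integer, and let $x$ be a general point.
\begin{itemize}
\item[i)] $U$ separates $a$-jets at $x$.
\item[ii)] If $U$ is birational, so is $U(-ax)$. On a smooth model where the moving part $M$ of $U$ is free, $U(-ax)$ then generates $\m_x^a\OO(M)$.
\end{itemize}
\end{lem}
\begin{proof}
Let $w$ be the largest integer such that $U$ separates $w$-jets at a general point. Then $U$ is killed by a differential operator of order $w+1$. Its symbol kills the initial forms at $x$ of the elements of $U$, so in each degree these forms span a space of dimension at most $w+1$. The largest multiplicity $\mu\ge w$ at $x$ of an element of $U$ therefore satisfies
\begin{equation}\label{wmu}
(w+1)(\mu+1)\ge\delta n .
\end{equation}

i) If $w<a$, the Seshadri constant of $K_S$ at a very general $x$ is at most $K_S^2/\mu$, which is bounded. So there is an irreducible curve $C$ of multiplicity $r\ge1$ at $x$ with $K_SC\le cr$, where $c$ is bounded. Such a curve has $C^2\ge r(r-1)$ by \cite{EL}. The index theorem forces $r=1$, and so $\gamma(S)\le c$, a contradiction.

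ii) For $b\le w$, let $Z_b$ be the set of pairs $x\ne x'$ such that $U$ separates $w$-jets at $x$ and $x'$ is a base point of $U(-bx)$. For such a pair, evaluation at $x'$ is given on $U$ by a unique nonzero differential operator of order less than $b$ at $x$.

The second projection of $Z_b$ has finite fibres. Otherwise we could differentiate along a curve of points $x$, and find a nonzero operator of order at most $w$ at $x$ killing $U$. So $\dim Z_b\le2$, and $U(-wx)$ has finite base locus for general $x$.

Suppose that a component of $Z_a$ dominates the first factor. Then it dominates the second too. Near a general point it is the graph of a local isomorphism $h$, and $u\circ h=Pu$ for all $u\in U$, where $P$ is a differential operator of order $r<a$. We have $r\ge1$ because $U$ is birational.

For fixed $l$, iterate to get very general points $x_0,\dots,x_l$. Evaluation at $x_i$ is an operator of order exactly $ir$ at $x_0$. By i) we may assume $w\ge2la$, so the $x_i$ are distinct. Also $\operatorname{mult}_{x_i}u\ge\operatorname{mult}_{x_0}u-la$. Intersect a member of multiplicity $\mu$ at $x_0$ with a general member of $U(-wx_0)$. By \eqref{wmu},
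\[4n+4\ge M^2\ge l\,w\mu/4\ge l\delta n/16 .\]
This is false for $l>100/\delta$. So $U(-ax)$ has no base point other than $x$, and at $x$ it generates $\m_x^a$ by i).

Finally, $U(-p)$ is birational for general $p$, by the trisecant lemma. By what we have just proved, $U(-p-ax)$ generates $\m_p\m_x^a\OO(M)$. Hence $U(-ax)$ is birational.
\end{proof}

By i), we may impose multiple points of fixed multiplicity at general points, one after another. The conditions are independent as long as the remaining space is large.

Regard $V$ as a space of rational functions. A \emph{ribbon} on $U\subset V$ is a linear map $\psi\colon U\to\C(S)$ that is not the restriction of a differential operator of order at most $1$, and for which
\[\Psi(uv)=u\psi(v)+v\psi(u)\]
is a well defined linear map on $U^2$. By linear algebra over $\C(S)$, a ribbon exists if the quadrics containing the image of $S$ cut out a scheme whose tangent space at a general point of the image has dimension at least $3$.

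\begin{lem}\label{ribbon}
Let $U$ carry a ribbon, with $\dim U\ge n/2$ and $\dim U^2\le5.05\dim U$. Then there is a large subspace $U_0\subset U$ with
\[\dim U^2\ge5.1\dim(U/U_0)+\dim U_0+\dim U_0^2-O(1),\qquad \dim U_0^2\ge3.9999\dim U_0 .\]
In particular $\dim U^2\ge4.9\dim U$.
\end{lem}
\begin{proof}
Let $U'\subset U$ be large, and assume that $\psi$ is still a ribbon on $U'$. We claim that, for fixed $c$, the pair of $c$-jets of $(F,\Psi F)$ at a general point $x$ is arbitrary as $F$ ranges over $U'^2$. Otherwise there are operators $P,P'$ of order at most $c$, not both zero, with
\begin{equation}\label{pde}
P(uv)+P'(u\psi(v)+v\psi(u))=0\qquad\text{for all }u,v\in U' .
\end{equation}
By Lemma \ref{jets}, $P'\ne0$. If $u$ vanishes to order $c+1$ at $x$, then $P'(v\psi(u))(x)=0$ for all $v\in U'$. Since the $c$-jet of $v$ is arbitrary, $\psi(u)(x)=0$. Thus $\psi$ is given on $U'$ by a differential operator, of order between $2$ and $c$.

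As $U'$ separates $2c$-jets, \eqref{pde} then holds for all holomorphic germs $u,v$. In local coordinates $z$, subtract the identity for $(e^{(\xi+\eta)\cdot z},1)$ from that for $(e^{\xi\cdot z},e^{\eta\cdot z})$. The terms of top degree give, for the principal symbols,
\[\sigma_{P'}(\xi+\eta)\,\bigl(\sigma_\psi(\xi)+\sigma_\psi(\eta)-\sigma_\psi(\xi+\eta)\bigr)=0 .\]
So $\sigma_\psi$ is linear, which is absurd. This proves the claim.

Now replace $U'$ by $\{u\in U':\ u\in\m_x^{60},\ \psi(u)\in\m_x^{20}\}$. The dimension drops by at most $1830+210=2040$. Every $F$ in the new square satisfies $F\in\m_x^{120}$ and $\Psi F\in\m_x^{80}$. By the claim, the dimension of the square drops by at least $7260+3240>5.1\cdot2040$.

Start from $U$ and repeat this step. We cannot reach dimension below $n/1000$, since that would give $\dim U^2>5.05\dim U$. So at some step we pass from $U'$ to a large $U_0$ on which $\psi$ is an operator of order at most $1$. After subtracting this operator, $\psi(U_0)=0$, while $\psi(u)\ne0$ for some $u\in U'$. Then $\Psi$ kills $U_0^2$ and is injective on $uU_0$. So $\dim U'^2\ge\dim U_0^2+\dim U_0$, which gives the first inequality.

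For the second, impose general points of a fixed multiplicity $c$ on $U_0$. Each lowers the dimension by $\binom{c+1}2$, and that of the square by at least $\binom{2c+1}2$. The ratio tends to $4$ as $c$ grows, and we may continue until an arbitrarily small fixed proportion of $U_0$ is left.
\end{proof}

We now produce a ribbon. A general section of the canonical image by two hyperplanes is just outside the range of section 4. We move inside that range by making the two canonical curves very singular, and then remove most of the singular points one at a time.

\begin{prop}\label{exist}
If $V$ is birational, then some $U\subset V$ with $\dim U\ge0.9999\,n$ carries a ribbon.
\end{prop}
\begin{proof}
Let $S'\to S$ be a smooth model on which the moving part $M$ of $|K_S|$ is free. For $\lfloor10^{-7}n\rfloor\le k\le n/2000$, choose general points $x_1,\dots,x_k$. Blow them up, let $E$ be the sum of the exceptional curves, and put
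\[V_t=V\Bigl(-t\sum x_i\Bigr)=H^0(M-tE).\]
By Lemma \ref{jets}, $V_{60}$ has dimension $n-1830k\ge0.085\,n$, and it is birational and free.

\emph{Step 1: the finite set.} General $s_1,s_2\in V_{60}$ cut out a reduced set $\Gamma$ of $d=M^2-3600k$ points. Its monodromy is the full symmetric group \cite[Ch.~III]{ACGH}. Let $A$ be the image of $V_{40}$ in $\C^\Gamma$. The residue theorem applies to sections of $K_{S'}+E+2(M-60E)$. This divisor exceeds $3(M-40E)$ by an effective divisor disjoint from $\Gamma$, so \eqref{cubic} holds.

We now use the Koszul resolution of the ideal of $\Gamma$ twice.

First, the kernel of $V_{40}\to A$, taken modulo $\langle s_1,s_2\rangle$, injects into $H^1(-M+80E)$. This group is dual to $H^1(K_{S'}+M-79E)$. It vanishes, because $H^1(K_{S'}+M)=0$ and $V^2$ surjects onto $\bigoplus\OO/\m_{x_i}^{79}$; the latter holds since $V$ surjects onto $\bigoplus\OO/\m_{x_i}^{60}$. Therefore
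\begin{equation}\label{md}
m=n-820k-2,\qquad 4m-d\ge320k-12 .
\end{equation}

Second, let $J\subset I$ come from the quadrics in $V_{40}$ whose value lies in $s_1V_{20}+s_2V_{20}$. Then $I/J$ injects into $H^1(40E)$, which is dual to $H^1(K_{S'}-39E)$. The conditions at the $x_i$ are independent, so this group has dimension $q(S)=o(n)$.

Thus the numerical hypotheses of Proposition \ref{lift} hold for all our $k$, with one fixed $\epsilon$.

\emph{Step 2: changing $k$ by one.} Fix $l=2\cdot10^6$. For $i\in\{0,l\}$ and $D\subset\Gamma$ with $|D|=i$, put
\[\rho_k(i)=\dim\bigl(V_{40}(-D)^2+s_1V_{20}+s_2V_{20}\bigr).\]
Then $\rho_k(0)-\rho_k(l)=h_J(0)-h_J(l)$. We may equally choose $D$ general first, and then $s_1,s_2$ general in $V_{60}(-D)$. We claim that
\begin{equation}\label{cont}
0\le\Delta:=\rho_{k-1}(i)-\rho_k(i)<l .
\end{equation}

Work with $k-1$ points. Consider the matrix with columns $f_\alpha g_\alpha$, $s_1u_\alpha$ and $s_2u'_\alpha$ in $H^0(2K_S)$, for sufficiently many indices $\alpha$. The parameters are
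\[f_\alpha,g_\alpha\in V_{40}(-D),\qquad s_1,s_2\in V_{60}(-D),\qquad u_\alpha,u'_\alpha\in V_{20}.\]
The generic rank is $\rho=\rho_{k-1}(i)\le5n+5$. A nonzero $\rho\times\rho$ minor is a polynomial of degree $2\rho$ in the parameters.

Choose $r=\lfloor10^{-5}n\rfloor$ further general points $z_j$. Let $\Pi_j$ be the linear subspace where the three kinds of parameters vanish at $z_j$ to orders $40$, $60$ and $20$ respectively. The generic rank on $\Pi_j$ is $\rho_k(i)$. So $\Delta\ge0$, and our minor vanishes to order at least $\Delta$ along each $\Pi_j$.

By Lemma \ref{jets} the conditions at the $z_j$ are independent. In suitable linear coordinates the $\Pi_j$ are therefore defined by disjoint sets of variables. Each monomial of the minor has degree at least $\Delta$ in each set. Hence $r\Delta\le2\rho$, which proves \eqref{cont}.

\emph{Step 3: descending induction.} We show that $\tau_I(0)\ge1$ for all our $k$. For $k=\lfloor n/2000\rfloor$, \eqref{md} gives $\dim A^2\le d-m\le2.74\,m$, and Proposition \ref{start} applies.

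Assume the statement for $k$. Since $J\subset I$, \eqref{drop} and \eqref{mono} give $\rho_k(0)-\rho_k(l)\ge2l$. By \eqref{cont}, $\rho_{k-1}(0)-\rho_{k-1}(l)>l$. So for $k-1$ points we have $\tau_J(i)\ge1$ for some $i<l$, and hence for $i=l$. Proposition \ref{lift} gives $\tau_I(0)\ge1$.

Finally take $k=\lfloor10^{-7}n\rfloor$ and $U=V_{40}$. A point $p\in\Gamma$ is a general point of $S$. A nonzero element of $T_p(I,\emptyset)$ is tangent to all quadrics containing the image of $S$. It is not tangent to $S$, because it kills $s_1$ and $s_2$, which are local coordinates at $p$. So $U$ carries a ribbon.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintwo}]
We first find a non-birational $U_0\subset V$ with $\dim U_0\ge0.99\,n$. If $V$ is not birational, take $U_0=V$. Otherwise apply Lemma \ref{ribbon} to the space $U$ of Proposition \ref{exist}. With \eqref{basic} we get
\[5n+O(1)\ge5.1\cdot0.9999\,n-0.1001\dim U_0 .\]
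Hence $\dim U_0\ge0.99\,n$, and $\dim U_0^2\le5n-\dim U_0+O(1)\le4.1\dim U_0$.

Suppose that $U_0$ is birational. The moving intersection of two general members $s_1,s_2$ is then a symmetric set, with $A=U_0/\langle s_1,s_2\rangle$, and \eqref{cubic} holds by the residue theorem. Also
\[\dim A^2\le\dim U_0^2-(2\dim U_0-1)\le2.74\dim A .\]
By Proposition \ref{start}, $U_0$ carries a ribbon. This contradicts the last assertion of Lemma \ref{ribbon}.

So $U_0$ maps $S$ with degree at least $2$ onto its image $Y_0$, which is a surface by Lemma \ref{jets}. Impose on $U_0$ multiplicity $100$ at $\lfloor0.98\,n/5050\rfloor$ general points. Two general members of the resulting system have an isolated intersection of multiplicity at least $10^4$ at each of them. Hence $\deg Y_0\ge1.9\,n$. By \eqref{basic} the map has degree exactly $2$, and $K_S^2\ge3.8\,n>3\chi(S)$.

Let $\sigma$ be the corresponding involution, with $t$ isolated fixed points and fixed curve $R$. Let $W$ be the quotient of the blow-up of $S$ at these points. The space $U_0$ spans a line over $\C(W)$. This line is stable under $\sigma$, because $U_0\cap\sigma U_0\ne0$. So $U_0$ lies in an eigenspace of $\sigma$.

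If $U_0$ were invariant, $W$ would have birational canonical map, and $K_S^2\ge2(2.97\,n-7)$ would contradict \eqref{basic}. So $U_0$ is anti-invariant, and $\chi(W)\le0.01\,n+1$.

Let $H$ be the nef $\mathbf Q$-divisor on $W$ that pulls back to $K_S$. Then $H^2\ge1.9\,n$ and $2HK_W=K_S(K_S-R)$. The holomorphic Lefschetz number of $\sigma$ is $2\chi(W)-\chi(S)$, so \eqref{lef} gives
\begin{equation}\label{double}
K_S^2-4\chi(S)=2HK_W+t-8\chi(W).
\end{equation}
In particular $HK_W\le4\chi(W)$.

If $W$ is of general type, its minimal model has $K^2\ge\max\{1,2\chi(W)-6\}\ge\chi(W)/3$. The index theorem then gives $\chi(W)\ge H^2/48>0.03\,n$, a contradiction.

If $W$ has Kodaira dimension $1$, let $F$ be its elliptic fibre. By the canonical bundle formula, the canonical class of the minimal model is numerically $cF$, with $c\ge\max\{\chi(W)-2,\,1/42\}$. So $HF\le336$, and $\gamma(S)$ is bounded, again a contradiction.
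\end{proof}

\section{Covers of product type}

\begin{prop}\label{typeP}
There is a constant $\gamma_1$ such that, if \ref{assu} holds and $\gamma(S)>\gamma_1$, then $\phi$ has degree $2$ and is of product type.
\end{prop}
\begin{proof}
By Proposition \ref{sign} and Theorem \ref{maintwo}, $\deg\phi=2$ and $S$ has an involution $\sigma$ whose quotient $W$ has Kodaira dimension at most $0$. We keep the notation of the last proof. The canonical map of $S$ is birational, so $p_g(W)>0$. Hence the minimal model $Y$ of $W$ is K3 or abelian. From \eqref{double} and Proposition \ref{sign} we obtain
\[0\le HK_W\le8,\qquad K_SB\le4\chi(S)-K_S^2\le16 .\]

Write $\C(X)=\C(S)(\sqrt f)$. Multiplying $f$ by a square, we may assume $f\ne\bar f:=\sigma f$. Define $Y'$ over $Y$, and $Z$ over $Y'$, by
\[\nu^2=f\bar f,\qquad z^2=f+\bar f+2\nu .\]
If $z_1,z_2$ lie over $\nu,-\nu$, then $z_1z_2=\pm(f-\bar f)$, and $(z_1+z_2)^2$ is $4f$ or $4\bar f$ accordingly. So $X$ is the Weil restriction of $Z$, and $S$ is its quotient by the involution changing both $z_i$.

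If $f\bar f$ is a square in $\C(Y)$, then $X$ is a $(\mathbf Z/2)^2$-cover of $Y$. Its intermediate quotients are $S$ and the components $Z_1,Z_2$ of $Z$. Therefore
\[0=p_g(X)-p_g(S)=(p_g(Z_1)-1)+(p_g(Z_2)-1),\]
and $p_g(Z_1)=p_g(Z_2)=1$.

Otherwise $Y'$ is irreducible. Let $B'\subset W$ be its branch curve. Along a component of $B'$ the norm $f\bar f$ has odd order. So $f$ has odd order along a curve on the blow-up of $S$ that maps birationally onto that component. Such a curve is either exceptional or a component of $B$. Hence $HB'\le K_SB\le16$.

Take $Y'$ smooth with a morphism to $W$, and let $H'$ be the pull-back of $H$. Then
\[H'^2=K_S^2,\qquad H'K_{Y'}=2HK_W+HB'\le32 .\]
If $Y'$ is of general type, the index theorem bounds $K_S^2$. If it has Kodaira dimension $1$, its elliptic fibres have $H'$-degree at most $42\cdot32$. In both cases $\gamma(S)$ is bounded. So for large $\gamma_1$ the surface $Y'$ has Kodaira dimension $0$. Since $p_g(Y')>0$, it is birationally K3 or abelian.

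In particular $\C(Y')\ne\C(S)$. The Galois closure $\C(S)(\sqrt f,\sqrt{\bar f})$ over $\C(Y)$ is therefore dihedral of order $8$. Both $p_g(X)-p_g(S)$ and $p_g(Z)-p_g(Y')$ equal the multiplicity of the two-dimensional irreducible representation in its space of holomorphic $2$-forms. Hence $p_g(Z)=1$.
\end{proof}

\section{Covers of fibred type}

The next lemma combines Xiao's method \cite{Xi} with the second multiplication map, following Lu and Zuo \cite{LZ}. We write $\chi_f=\deg f_*\omega_f$.

\begin{lem}\label{slope}
For each $g\ge22$ there is $c_g>4$ such that $\omega_f^2\ge c_g\chi_f$ for every relatively minimal fibration $f$ of genus $g$ whose general fibre is neither hyperelliptic nor bielliptic.
\end{lem}
\begin{proof}
Let $\mathcal E_1\subset\dots\subset\mathcal E_s=f_*\omega_f$ be the Harder--Narasimhan filtration. Let $r_i=\operatorname{rk}\mathcal E_i$, let $\mu_i$ be the slope of $\mathcal E_i/\mathcal E_{i-1}$, and put $x_i=\mu_i-\mu_{i+1}\ge0$, with $\mu_{s+1}=0$. Then $\chi_f=\sum r_ix_i$. Let $d_i$ be the degree of the moving part of $\mathcal E_i$ on a general fibre, and let $\theta_i$ be the rank of the image of $\Sym^2\mathcal E_i$ in $f_*\omega_f^{\otimes2}$. We have
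\[\omega_f^2\ge2\sum d_ix_i,\qquad\omega_f^2\ge(2g-2)\mu_1,\qquad\omega_f^2+\chi_f\ge2\sum\theta_ix_i .\]
The first two inequalities are Xiao's. The third holds because $f_*\omega_f^{\otimes2}$ is nef of degree $\omega_f^2+\chi_f$, and the image of $\Sym^2\mathcal E_i$ has minimal slope at least $2\mu_i$.

Suppose that some $\mathcal E_i$ maps the general fibre with degree $2$ onto a curve of genus $h$ with $g\ge4h+1$. Then $\omega_f^2\ge\frac{4(g-1)}{g-h}\chi_f$ by \cite{CS}, and we are done since $h\ge2$.

Otherwise we claim that $d_i+\theta_i\ge5r_i-5$ for all $i$. Drop the index; we may assume $r\ge2$. Let the fibre map with degree $c$ onto a curve of degree $e=d/c$ and genus $h$. Then $e\ge r-1$, and $\theta\ge r+\min\{e,2r-3\}$ by general position \cite[Ch.~III]{ACGH}.
\begin{itemize}
\item If $c=1$, the claim follows from Clifford's inequality $d\ge2r-2$.
\item If $c\ge3$, or if $c=2$ and $e\ge2r-3$, it is immediate.
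\item If $c=2$ and $e<2r-3$, the series on the image is nonspecial, so $e\ge r-1+h$. Since $e\le g-1\le4h-1$, we get $r\le3h$. Then $d+\theta\ge3e+r\ge5r-3$.
\end{itemize}

Averaging the first and third inequalities now gives $\omega_f^2\ge\frac92\chi_f-5\mu_1$. With the second, this yields $\omega_f^2\ge\frac{9(g-1)}{2g+3}\chi_f$. The coefficient exceeds $4$ for $g\ge22$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{typeP} we may assume $\gamma(S)\le\gamma_1$. For large $p_g$ the surface $S$ then has a fibration $f\colon S\to C$ of genus $g\le\gamma_1/2+1$. Its general fibre is not hyperelliptic, because the canonical map of $S$ is birational.

Resolve the indeterminacy of $\phi$. The trace splits the direct image of $\omega_{X/C}$ as $f_*\omega_f\oplus\mathcal E$. The bundle $\mathcal E$ has positive rank and is nef by Fujita's theorem. The equality $p_g(X)=p_g(S)$ says that $h^0(\mathcal E\otimes\omega_C)=0$. By Riemann--Roch,
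\[\deg\mathcal E+(g(C)-1)\operatorname{rk}\mathcal E\le0 .\]
So $g(C)\le1$ and $0\le\deg\mathcal E\le\operatorname{rk}\mathcal E$.

It follows that $\omega_f^2-K_S^2$ and $\chi_f-p_g$ are bounded. By Proposition \ref{sign}, $\omega_f^2\le4\chi_f+O(1)$. Only finitely many values of $g$ occur. So for large $p_g$, Lemma \ref{slope} shows that $g\le21$ or the general fibre is bielliptic.
\end{proof}

\begin{thebibliography}{ACGH}
\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, \emph{Geometry of algebraic curves I}, Springer, 1985.
\bibitem[BPS]{BPS} M. A. Barja, R. Pardini, L. Stoppino, Surfaces on the Severi line, J. Math. Pures Appl. 105 (2016).
\bibitem[Be]{Be} A. Beauville, L'application canonique pour les surfaces de type g\'en\'eral, Invent. Math. 55 (1979).
\bibitem[Bi]{Bi} Nguyen Bin, Some infinite sequences of canonical covers of degree 2, arXiv:1907.13584.
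\bibitem[CL]{CL} J.-X. Cai, W. Liu, Automorphisms of surfaces of general type with $q=1$ acting trivially in cohomology, arXiv:1308.3952.
\bibitem[CPT1]{CPT1} C. Ciliberto, R. Pardini, F. Tovena, Prym varieties and the canonical map of surfaces of general type, arXiv:math/0005257.
\bibitem[CPT2]{CPT2} C. Ciliberto, R. Pardini, F. Tovena, Regular canonical covers, arXiv:math/0110080.
\bibitem[CS]{CS} M. Cornalba, L. Stoppino, A sharp bound for the slope of double cover fibrations, Michigan Math. J. 56 (2008).
\bibitem[CZ]{CZ} A. Couvreur, G. Z\'emor, Freiman's $3k-4$ theorem for function fields, arXiv:2408.00183.
\bibitem[EL]{EL} L. Ein, R. Lazarsfeld, Seshadri constants on smooth surfaces, Ast\'erisque 218 (1993).
\bibitem[Ha]{Ha} J. Harris, with D. Eisenbud, \emph{Curves in projective space}, Presses de l'Universit\'e de Montr\'eal, 1982.
\bibitem[Ko]{Ko} K. Konno, Even canonical surfaces with small $K^2$, II, Rend. Sem. Mat. Univ. Padova 93 (1995).
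\bibitem[LZ]{LZ} X. Lu, K. Zuo, On the slope conjecture of Barja and Stoppino for fibred surfaces, arXiv:1504.06276.
\bibitem[MP1]{MP1} M. Mendes Lopes, R. Pardini, Irregular canonical double surfaces, Nagoya Math. J. 152 (1998).
\bibitem[MP2]{MP2} M. Mendes Lopes, R. Pardini, On the degree of the canonical map of a surface of general type, arXiv:2103.01912.
\bibitem[Pa]{Pa} R. Pardini, The Severi inequality $K^2\ge4\chi$ for surfaces of maximal Albanese dimension, Invent. Math. 159 (2005).
\bibitem[Pe]{Pe} I. Petrakiev, A step in Castelnuovo theory via Gr\"obner bases, arXiv:math/0604517.
\bibitem[Re]{Re} M. Reid, Quadrics through a canonical surface, Lecture Notes in Math. 1417, Springer, 191--213.
\end{thebibliography}
\end{document}
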